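\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\title[Rectifiability and endpoint uniqueness]
{Rectifiability of reflectionless measures and endpoint uniqueness for Cauchy integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a finite complex measure in the plane, without atoms, whose principal
value Cauchy integral $C^\mu$ is zero $|\mu|$-almost everywhere. Melnikov,
Poltoratski and Volberg proved that $\mu=0$ if the maximal function $C^\mu_*$ is in
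$L^1(|\mu|)$. We show, with no assumption on $C^\mu_*$, that $\mu$ is absolutely
continuous with respect to length on countably many rectifiable curves. Hence
uniqueness holds unconditionally for purely unrectifiable measures, and in general
summability is needed only where the linear density of $|\mu|$ is positive and finite.
For positive measures we also replace summability by the condition
$\mu\{C^\mu_*>t\}=o(1/t)$, in which $o$ cannot be changed to $O$. For complex measures
we obtain this endpoint when the maximal density is added to $C^\mu_*$.
\end{abstract}

\maketitle

\section{Introduction}

We study measures that live on the zero set of their own Cauchy integral. Let $M$ be
the space of finite complex Borel measures in $\C$, and let $M_c$ consist of those
without atoms. For $\mu\in M$ put
$$
C^\mu_\e(z)=\int_{|\zeta-z|>\e}\frac{d\mu(\zeta)}{\zeta-z},\qquad
C^\mu(z)=\lim_{\e\to0}C^\mu_\e(z),\qquad
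C^\mu_*(z)=\sup_{\e>0}|C^\mu_\e(z)|.
$$
An equation such as $C^\mu(z)=0$ includes the existence of the limit. With $B(z,r)$
the closed disc, the corresponding notation for densities is
$$
D^\mu_r(z)=\frac{|\mu|(B(z,r))}{r},\qquad
\overline D{}^\mu(z)=\limsup_{r\to0}D^\mu_r(z),\qquad
D^\mu_*(z)=\sup_{r>0}D^\mu_r(z).
$$
Area and length are denoted by $m_2$ and $\HH^1$. We call $\mu$ {\it rectifiable} if
$|\mu|\ll\HH^1$ and $|\mu|$ is carried by countably many rectifiable curves.

A nonzero $\mu\in M_c$ with $C^\mu=0$ $|\mu|$-a.e.\ is called {\it reflectionless}. The
uniqueness problem asks which classes of measures contain no reflectionless member.
Tolsa and Verdera \cite{TV} showed that the measures $\mu\ll m_2$ form such a class, as
do the measures of linear growth and finite Menger curvature. Melnikov, Poltoratski and
Volberg \cite[Theorem 2.1]{MPV} proved the same for the measures with
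$C^\mu_*\in L^1(|\mu|)$. They also found that reflectionless measures exist, the
arcsine distribution on $[-1,1]$ being one, and they posed the problem of describing
them. See also \cite{JN}, where the word is used for a different, related notion.

Something is known about the possible structure of such a measure. By a theorem of
Jones and Poltoratski \cite{JP}, a reflectionless measure on the line is absolutely
continuous. In the plane Tolsa \cite{T2}, extending work of Mattila \cite{Ma2}, proved
that a positive $\mu\in M_c$ with $C^\mu_*<\infty$ $\mu$-a.e.\ is the sum of a
rectifiable measure and a measure of zero linear density. The set $\{C^\mu=0\}$ is
null for the part of $\mu$ that is absolutely continuous with respect to area
\cite[Section 4]{MPV}; see \cite{APR} for a related result in all dimensions. These
theorems leave room for singular reflectionless measures of zero linear density, for
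example of dimension between $1$ and $2$.

We show that there are none: {\it every reflectionless measure is rectifiable}. The
result is local. For any complex $\mu\in M_c$, the restriction of $\mu$ to
$\{C^\mu=0\}$ is rectifiable (Theorem \ref{rect}). So the summability assumption of
\cite{MPV} can be dropped altogether for measures that charge no rectifiable curve.
For all other measures it has to be checked only on the set
$$
R_\mu=\{z:\ \lim_{r\to0}D^\mu_r(z)\text{ exists and lies in }(0,\infty)\}.
$$

We also consider the gap between $L^1$, where \cite{MPV} gives uniqueness, and weak
$L^1$, which contains the maximal function of the arcsine distribution. For positive
measures the condition $\mu\{C^\mu_*>t\}=o(1/t)$ turns out to imply uniqueness, so that
example sits exactly at the threshold. For complex measures the same holds with
$C^\mu_*+D^\mu_*$ in place of $C^\mu_*$. We have not been able to remove $D^\mu_*$ from
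this last statement for arbitrary complex measures, and that question remains open.

The main theorem is stated in Section \ref{weak}, where the part involving
$C^\mu_*+D^\mu_*$ is proved. In Section \ref{dens} we estimate $D^\mu_*$ in terms of
$C^\mu_*$. The proof combines Melnikov's symmetrization \cite{Me} with a variant of the
suppressed kernels of Nazarov, Treil and Volberg \cite{NTV3}. Section \ref{zero}
treats rectifiability. It rests on a lower bound for $\int\log|C^\nu|\,d\nu$ when
$\nu\ge0$. For harmonic measure such bounds are the basis of the work of Carleson
\cite{Ca}, Jones and Wolff \cite{JW}, and Wolff \cite{W}. To pass from complex to
positive measures we adapt Forelli's argument for the abstract F.~and M.~Riesz theorem,
see \cite{Fo} and \cite[Chapter II]{Ga}.

\section{Measures with weakly summable maximal functions}\label{weak}

Our main result is the following.

\begin{theorem}\label{main}
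Let $\mu\in M_c$ and suppose that $C^\mu=0$ $|\mu|$-a.e. Then $\mu$ is rectifiable.
Moreover, each of the following conditions implies that $\mu\equiv0$:
\begin{enumerate}
\item[(a)] $\int_{R_\mu}C^\mu_*\,d|\mu|<\infty$;
\item[(b)] $\mu\ge0$ and $\mu\{C^\mu_*>t\}=o(1/t)$ as $t\to\infty$;
\item[(c)] $\liminf_{t\to\infty}t\,|\mu|\{C^\mu_*+D^\mu_*>t\}=0$.
\end{enumerate}
\end{theorem}

We begin with a quantitative form of (c). The notation $X\lesssim Y$ means that
$X\le AY$ with an absolute constant $A$.

\begin{theorem}\label{tail}
If $\mu\in M_c$ and $C^\mu=0$ $|\mu|$-a.e., then
$$
\sup_{s>0}\ s^2\,\big(m_2\{|C^\mu|>s\}\big)^{1/2}\lesssim
\liminf_{t\to\infty}\ t\,|\mu|\{C^\mu_*+D^\mu_*>t\}.
$$
\end{theorem}

A few elementary estimates will be used throughout. For $\mu\in M$ and $r>0$ let
$$
K^\mu_r(x)=\int\frac{\overline{y-x}}{|y-x|^2+r^2}\,d\mu(y),\qquad
P^\mu_r(x)=\int\frac{r\,d|\mu|(y)}{|y-x|^2+r^2}.
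$$
The function $K^\mu_r$ is the average of the $C^\mu_\e$ against the probability measure
$d\big(\e^2/(\e^2+r^2)\big)$. This and a splitting into dyadic annuli give
\begin{equation}\label{KP}
|K^\mu_r(x)|\le C^\mu_*(x),\qquad
P^\mu_r(x)\lesssim\sum_{k\ge0}2^{-k}D^\mu_{2^kr}(x).
\end{equation}
If $L\ge1$, $|x-x'|\le Lr$ and $r/L\le r'\le Lr$, then
\begin{equation}\label{move}
|C^\mu_{r'}(x')-C^\mu_r(x)|+|K^\mu_{r'}(x')-C^\mu_r(x)|\le A_L\,P^\mu_r(x),
\end{equation}
where $A_L$ depends only on $L$. Indeed, the three kernels are bounded by $L/r$, and
for $|y-x|>3Lr$ they differ by $O(Lr/|y-x|^2)$.

\begin{proof}[Proof of Theorem \ref{tail}]
We use the symmetrization from \cite[Theorem 2.2]{MPV}, with a truncation that varies
from point to point. We may assume that the lower limit is finite. Let $t$ run through
a sequence on which it is attained, and put
$$
G=\{C^\mu_*+D^\mu_*\le t\},\qquad \delta=|\mu|(\C\setminus G),\qquad d(x)=\dist(x,G).
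$$
Then $\delta\to0$, and $G$ is nonempty for large $t$. For $\e\ge0$ consider the
symmetric set
$$
W_\e=\big\{(x,y):\ |x-y|>\e,\ \ |x-y|>\min(d(x),d(y))\big\},
$$
and for $\e>0$ let
$$
T_\e(x)=\int_{\{y:\,(x,y)\in W_\e\}}\frac{d\mu(y)}{y-x}.
$$
On $G$ we have $T_\e=C^\mu_\e$. For arbitrary $x$ put $r=\max(\e,d(x))$. The domain of
integration contains $\{|y-x|>r\}$ and is contained in $\{|y-x|>r/2\}$, so
$|T_\e(x)-C^\mu_r(x)|\le2D^\mu_r(x)$. There is a point of $G$ within distance $2r$ of
$x$. Applying \eqref{KP} and \eqref{move} at that point we get $|T_\e(x)|\lesssim t$.

For $m_2$-a.e.\ $z$ the function $1/|x-z|$ is in $L^1(|\mu|)$. For such $z$ the identity
$$
\frac1{(x-z)(y-z)}=\frac1{y-x}\Big(\frac1{x-z}-\frac1{y-z}\Big)
$$
gives
$$
\iint_{W_\e}\frac{d\mu(x)\,d\mu(y)}{(x-z)(y-z)}=2\int\frac{T_\e(x)}{x-z}\,d\mu(x).
$$
Let $\e\to0$. The contribution of $G$ to the right side tends to zero by dominated
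convergence. The complement of $W_0$ lies in the union of $(\C\setminus G)^2$ and the
diagonal, and the diagonal is null because $\mu$ has no atoms. Therefore
$$
|C^\mu(z)|^2\lesssim t\,I(z)+I(z)^2,\qquad\text{where}\quad
I(z)=\int_{\C\setminus G}\frac{d|\mu|(x)}{|x-z|}.
$$
Since $\int_FI\,dm_2\lesssim\delta\, m_2(F)^{1/2}$ for every Borel set $F$, we have
$m_2\{I>u\}\lesssim(\delta/u)^2$. Hence
$$
m_2\{|C^\mu|>s\}\lesssim (t\delta)^2s^{-4}+\delta^2s^{-2},
$$
and it remains to let $t\to\infty$.
\end{proof}

Under condition (c) we obtain $C^\mu=0$ $m_2$-a.e. Since $\bar\partial C^\mu=-\pi\mu$
as distributions, $\mu\equiv0$. This proves part (c) of Theorem \ref{main}.

\medskip
\noindent{\bf Remark.} The measure $d\mu=\pi^{-1}(1-x^2)^{-1/2}dx$ on $[-1,1]$ is
reflectionless, and $C^\mu_*\lesssim(1-x^2)^{-1/2}$ on $(-1,1)$
\cite[Section 5]{MPV}. The same bound holds for $D^\mu_*$. Thus
$\mu\{C^\mu_*+D^\mu_*>t\}=O(1/t)$, and neither (b) nor (c) can be relaxed to a bound
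$O(1/t)$.

\section{The density of a measure and its maximal function}\label{dens}

The next inequality removes $D^\mu_*$ from Theorem \ref{tail} when $\mu\ge0$. Its last
term, which vanishes in that case, will let us apply it locally to complex measures.

\begin{theorem}\label{growth}
For every $\mu\in M_c$ and $t>0$,
$$
|\mu|\{D^\mu_*>t\}\lesssim\frac1{t^2}\int\min(C^\mu_*,t)^2\,d|\mu|
+\big\|\mu-|\mu|\big\|.
$$
\end{theorem}

We first prove two lemmas. The first says that Melnikov's symmetrization stays
nonnegative for a suitable kernel with a variable cutoff.

\begin{lemma}\label{sym}
Let $\nu\in M$ be positive, and let $\Phi$ be a Borel function with values between two
positive constants. Put
$$
Q(x,y)=|x-y|^2+\frac{\Phi(x)^2+\Phi(y)^2}2,\qquad
T(x)=\int\frac{\overline{y-x}}{Q(x,y)}\,d\nu(y).
$$
Then
$$
\int|T|^2d\nu\ge\frac12\iiint\frac{\Phi(x)^2\,|y-z|^2}{Q(x,y)Q(y,z)Q(z,x)}
\,d\nu(x)\,d\nu(y)\,d\nu(z).
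$$
\end{lemma}

\begin{proof}
Let $a=|y-z|$, $b=|z-x|$, $c=|x-y|$. The left side is the triple integral of
$$
\frac{\frac12(b^2+c^2-a^2)\,Q(y,z)}{Q(x,y)Q(y,z)Q(z,x)}.
$$
By Heron's formula, the sum of the numerators over the three cyclic permutations of
$x,y,z$ is
$$
8S^2+\tfrac12\big(a^2\Phi(x)^2+b^2\Phi(y)^2+c^2\Phi(z)^2\big),
$$
where $S$ is the area of the triangle $xyz$. Discard $8S^2$ and use symmetry again.
\end{proof}

This lower bound is poor when the measure is concentrated near one point. The second
lemma rules out such concentration.

\begin{lemma}\label{spread}
There is an absolute constant $\gamma>0$ with the following property. Let
$\mu\in M_c$, $\nu=|\mu|$ and $\sigma=\mu-\nu$. Let $B=B(a,r)$ satisfy $\nu(B)=r$ and
$\nu(B(a,\rho))\le\rho$ for all $\rho\ge r$. If
\begin{equation}\label{good}
\nu(B\cap\{C^\mu_*>1\})\le r/4\qquad\text{and}\qquad|\sigma|(2B)\le r/10,
\end{equation}
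then $\iint_{B\times B}|y-z|^2\,d\nu(y)\,d\nu(z)\ge\gamma r^4$.
\end{lemma}

\begin{proof}
Suppose not. Then $\int_B|y_0-z|^2d\nu(z)<\gamma r^3$ for some $y_0\in B$. By
Chebyshev's inequality the set
$$
F=B\cap B(y_0,2\sqrt\gamma\,r)\cap\{C^\mu_*\le1\}
$$
has $\nu(F)\ge r/2$. As $\nu$ has no atoms, $s=\diam F$ satisfies
$0<s\le4\sqrt\gamma\,r$. Choose $x,x'\in F$ with $|x-x'|\ge s/2$, and put
$e=(x'-x)/|x'-x|$ and $\rho=4s$.

We differentiate $K^\mu_\rho$ in the direction $e$ at a point $\xi\in[x,x']$. With
$d=|z-\xi|$, the kernel $k(\xi)=\overline{(z-\xi)}/(d^2+\rho^2)$ satisfies
$$
|\partial_ek|\le\frac1{d^2+\rho^2},\qquad
-\re(e\,\partial_ek)\ge\frac{\rho^2-d^2}{(\rho^2+d^2)^2}.
$$
The last fraction is always at least $-1/(8\rho^2)$. For $z\in F$ we have $d\le s$, and
it is at least $4/(5\rho^2)$. Also $\nu(2B\setminus F)\le3r/2$. For $z\notin2B$ we have
$d\ge|z-a|/2$, so $\int_{\C\setminus2B}d^{-2}d\nu\le A/r$ with $A$ absolute. Writing
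$\mu=\nu+\sigma$ on $2B$, we obtain
$$
-\re\big(e\,\partial_eK^\mu_\rho(\xi)\big)\ge
\Big(\frac25-\frac3{16}-\frac1{10}\Big)\frac r{16s^2}-\frac Ar\ge\frac r{200s^2}
$$
if $\gamma$ is small. Integrating over $[x,x']$ and using \eqref{KP} at both endpoints
gives
$$
2\ge|K^\mu_\rho(x)-K^\mu_\rho(x')|\ge\frac r{400s}\ge\frac1{1600\sqrt\gamma},
$$
which is false for small $\gamma$.
\end{proof}

Here and in the next section we need to smooth a measure at a variable scale. Let
$\beta_{y,r}$ be normalized area on $B(y,r)$, with $\beta_{y,0}=\delta_y$. For
$\mu\in M$ and a function $\Phi\ge0$ with Lipschitz constant at most $1/4$, put
$$
\mu_\Phi=\int\beta_{y,\Phi(y)}\,d\mu(y).
$$
The Cauchy integral of $\beta_{y,r}$ at $x\ne y$ is
$\overline{(y-x)}/\max(|y-x|,r)^2$. If $|y-x|>2\Phi(x)$ then $\Phi(y)<|y-x|$, and
otherwise $\Phi(y)\ge\Phi(x)/2$. By Fubini's theorem, for $m_2$-a.e.\ $x$,
\begin{equation}\label{smooth}
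\begin{aligned}
&C^{\mu_\Phi}(x)=C^\mu(x)&&\text{if }\Phi(x)=0,\\
&|C^{\mu_\Phi}(x)-C^\mu_{2r}(x)|\le4D^\mu_{2r}(x)&&\text{if }\Phi(x)=r>0.
\end{aligned}
\end{equation}

We also use a known result of non-homogeneous Calder\'on--Zygmund theory. Recall that
the Menger curvature of a positive measure $\tau$ is
$\iiint R(x,y,z)^{-2}d\tau\,d\tau\,d\tau$, where $R$ is the circumradius.

\begin{thmA}
Let $\tau\in M$ be positive, with $|C^\tau|\le\lambda$ $m_2$-a.e. Then
$D^\tau_*\lesssim\lambda$, the Menger curvature of $\tau$ is finite, and
$$
\tau\{C^\sigma_*+D^\sigma_*>s\}\lesssim\lambda\|\sigma\|/s\qquad
\text{for all }\sigma\in M,\ s>0.
$$
\end{thmA}

See \cite[Chapters 2--4]{T3}. The hypothesis gives
$D^\tau_*+C^\tau_*\lesssim\lambda$ everywhere, and hence finite curvature \cite{Me}. The
$T(1)$ theorem \cite{NTV1,T1} then bounds the Cauchy transform on $L^2(\tau)$, which
implies the weak type estimate for $C^\sigma_*$ \cite{NTV2}. The estimate for
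$D^\sigma_*$ follows from the $5r$-covering lemma.

\begin{proof}[Proof of Theorem \ref{growth}]
Dividing $\mu$ by $t$, we may assume $t=1$. Put $\nu=|\mu|$ and $\sigma=\mu-\nu$. Let
$\e>0$. The constants $\eta\in(0,1/4]$ and $N=N(\eta)\ge1$ will be chosen below. Until
$\eta$ is fixed, the constants implied in $\lesssim$ do not depend on them.

\smallskip
{\it Step 1: the cutoff.} Call $B(y,r)$ a {\it stopping disc} if $\nu(B(y,r))\ge r$ or
$|K^\nu_r(y)|\ge N$. In the first case call it {\it heavy}. Stopping discs have radii at
most $\|\nu\|$. Define
$$
\Phi(x)=\max\Big\{\e,\ \sup\,(r-\eta|x-y|)\Big\},\qquad O=\{\Phi>\e\},
$$
where the supremum is over all stopping discs $B(y,r)$. The function $\Phi$ is bounded
and $\eta$-Lipschitz. If $r>\Phi(x)$, then $B(x,r)$ is not a stopping disc. Hence
\begin{equation}\label{above}
D^\nu_r(x)\le1,\qquad P^\nu_r(x)\lesssim1,\qquad|K^\nu_r(x)|\le N\qquad
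\text{for }r\ge\Phi(x).
\end{equation}
Put
$$
g(x)=\sup_{r\ge\Phi(x)}|K^\nu_r(x)|\le N,\qquad J=\int g^2\,d\nu.
$$

Let $x\in O$. Since $\nu(B(y,r))$ is upper semicontinuous and $K^\nu_r(y)$ is continuous
in $(y,r)$, the supremum defining $\Phi(x)$ is attained at a stopping disc $B(y,r)$. We
have $r\le\Phi(y)\le\Phi(x)+\eta|x-y|=r$, so that
$$
\Phi(y)=r\ge\Phi(x),\qquad|x-y|\le r/\eta.
$$
If this disc is not heavy, \eqref{move} and \eqref{above} give
$g(x)\ge|K^\nu_r(x)|\ge N-A(\eta)$, where $A(\eta)$ depends only on $\eta$. We take
$N=A(\eta)+1$, so that $g(x)\ge1$.

Now apply the $5r$-covering lemma to the discs $\eta^{-1}B$, where $B=B(y,r)$ runs over
the heavy discs with $\Phi(y)=r$. We get discs $B_j=B(y_j,r_j)$ of this kind such that
the $\eta^{-1}B_j$ are disjoint and the $5\eta^{-1}B_j$ cover $O\cap\{g<1\}$. By
\eqref{above}, $\nu(B_j)=r_j$. With $\ell=\sum r_j\le\|\nu\|$ we obtain
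\begin{equation}\label{O}
\nu(O)\le J+5\ell/\eta.
\end{equation}

\smallskip
{\it Step 2: an upper bound for $T$.} Define $T$ as in Lemma \ref{sym}. If
$\Phi(x)\ne\Phi(y)$, the larger value is taken at a point of $O$. Thus
$$
|\Phi(x)^2-\Phi(y)^2|\le2\eta|x-y|\big(\Phi(x)\chi_O(x)+\Phi(y)\chi_O(y)\big).
$$
Subtracting the kernels of $T$ and $K^\nu_{\Phi(x)}$, we find
$$
|T(x)-K^\nu_{\Phi(x)}(x)|\le2\eta\int\big(p(x,y)+p(y,x)\big)\,d\nu(y),\qquad
p(x,y)=\frac{\chi_O(x)\Phi(x)}{|x-y|^2+\Phi(x)^2}.
$$
Let $\mathcal M$ be the centered maximal operator with respect to $\nu$. It is bounded
on $L^2(\nu)$ with an absolute bound \cite[Chapter 2]{Ma1}. By \eqref{above},
$$
\int p(x,y)|v(y)|\,d\nu(y)\lesssim\chi_O(x)\,\mathcal Mv(x).
$$
Taking $v=1$ shows that $\int p(\cdot,y)\,d\nu(y)$ has norm $\lesssim\nu(O)^{1/2}$ in
$L^2(\nu)$. The same holds for $\int p(y,\cdot)\,d\nu(y)$ by duality, since its pairing
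with $|v|$ is $\lesssim\int_O\mathcal Mv\,d\nu\lesssim\nu(O)^{1/2}\|v\|_{L^2(\nu)}$.
Together with \eqref{O} this gives
\begin{equation}\label{upper}
\int|T|^2d\nu\lesssim J+\eta^2\nu(O)\lesssim J+\eta\,\ell.
\end{equation}

\smallskip
{\it Step 3: a lower bound for $T$.} On $B_j$ we have
$\frac34r_j\le\Phi\le\frac54r_j$. If $B_j$ satisfies \eqref{good}, then by Lemma
\ref{spread} the triples in $B_j^3$ contribute $\gtrsim r_j$ to the integral in Lemma
\ref{sym}. Since the discs $2B_j$ are disjoint, the radii of the remaining $B_j$ add up
to at most $4\nu\{C^\mu_*>1\}+10\|\sigma\|$. By \eqref{upper},
$$
\ell\lesssim J+\eta\,\ell+\nu\{C^\mu_*>1\}+\|\sigma\|.
$$
Fix $\eta$ so small that the term $\eta\ell$ can be absorbed on the left. From now on
$\eta$ and $N$ are absolute constants, and \eqref{O} yields
\begin{equation}\label{O2}
\nu(O)\lesssim J+\nu\{C^\mu_*>1\}+\|\sigma\|.
\end{equation}

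\smallskip
{\it Step 4: an estimate of $J$.} By \eqref{KP},
$$
g\le\min(C^\mu_*,N)+\min(h,N),\qquad\text{where}\quad
h(x)=\sup_{r\ge\Phi(x)}|K^\sigma_r(x)|.
$$
By \eqref{smooth}, \eqref{move} and \eqref{above}, the positive measure $\nu_\Phi$
satisfies $|C^{\nu_\Phi}|\lesssim1$ $m_2$-a.e. By \eqref{KP} and \eqref{move}, there is an
absolute $A$ such that $h(x)\le A\,(C^\sigma_*+D^\sigma_*)(x')$ for every
$x'\in B(x,\Phi(x))$. The definition of $\nu_\Phi$ and Theorem A now give
$$
\nu\{h>s\}\le\nu_\Phi\{C^\sigma_*+D^\sigma_*>s/A\}\lesssim\|\sigma\|/s.
$$
Hence $\int\min(h,N)^2d\nu\lesssim\|\sigma\|$, and \eqref{O2} becomes
$$
\nu(O)\lesssim\int\min(C^\mu_*,1)^2d\nu+\|\sigma\|.
$$
Finally, $O$ contains $\{\sup_{r>\e}D^\mu_r>1\}$. Letting $\e\to0$ completes the proof.
\end{proof}

Theorems \ref{tail} and \ref{growth} together give the following statement, which
contains part (b) of Theorem \ref{main}.

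\begin{corollary}\label{pos}
If $\mu\in M_c$ is positive and $C^\mu=0$ $\mu$-a.e., then
$$
\sup_{s>0}\ s^2\,\big(m_2\{|C^\mu|>s\}\big)^{1/2}\lesssim
\liminf_{t\to\infty}\frac1t\int_0^tu\,\mu\{C^\mu_*>u\}\,du.
$$
\end{corollary}

\begin{proof}
By Chebyshev's inequality and Theorem \ref{growth},
$$
t\,\mu\{C^\mu_*+D^\mu_*>2t\}\lesssim\frac1t\int\min(C^\mu_*,t)^2d\mu
=\frac2t\int_0^tu\,\mu\{C^\mu_*>u\}\,du.
$$
Now apply Theorem \ref{tail}.
\end{proof}

The next corollary is due to Tolsa \cite{T2} for positive measures, and to Jones and
Poltoratski \cite{JP} for measures on the line.

\begin{corollary}\label{finite}
If $\mu\in M_c$, then $D^\mu_*<\infty$ at $|\mu|$-a.e.\ point where $C^\mu_*<\infty$.
\end{corollary}

\begin{proof}
Suppose that $F=\{C^\mu_*<\infty,\ D^\mu_*=\infty\}$ has positive measure. Write
$\mu=b|\mu|$ with $|b|=1$. Choose $z_0$ which is, with respect to $|\mu|$, a density
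point of $F$ and a Lebesgue point of $b$. We may assume that $b(z_0)=1$. Let $B$ be a
disc centered at $z_0$ with $|\mu|(\partial B)=0$. At the points of $F$ interior to $B$,
the measure $\mu|_B$ still has a finite maximal function and infinite maximal density.
Apply Theorem \ref{growth} to $\mu|_B$ and let $t\to\infty$. By dominated convergence,
$$
|\mu|(B\cap F)\lesssim|\mu|(B\setminus F)+\int_B|b-1|\,d|\mu|.
$$
This fails when $B$ is small.
\end{proof}

\section{The zero set of $C^\mu$}\label{zero}

We now prove the local form of the first assertion of Theorem \ref{main}.

\begin{theorem}\label{rect}
For every $\mu\in M_c$, the restriction of $\mu$ to $\{C^\mu=0\}$ is rectifiable.
\end{theorem}

The main task is to exclude points of zero density. The reason they cannot occur is
that the Cauchy integral of a smooth positive measure cannot be very small on a fixed
part of its mass while remaining bounded elsewhere.

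\begin{lemma}\label{entropy}
If $\nu$ is a probability measure with a $C^\infty$ density supported in $B(0,R)$, then
$$
\int\log|C^\nu|\,d\nu\ge-1-\log R.
$$
\end{lemma}

\begin{proof}
The potential $U(z)=\int\log|z-\zeta|\,d\nu(\zeta)$ is smooth and subharmonic, with
$\Delta U=2\pi\nu$ and $|\nabla U|=|C^\nu|$. Its mean over $\{|z|=R\}$ is $\log R$, so
$u_0=\min U\le\log R$. For large $L$ the bounded open set $\Omega=\{U<L\}$ contains
$B(0,R)$ and has a smooth boundary. On this boundary $\log|\nabla U|=-L+o(1)$ as
$L\to\infty$, and the flux of $\nabla U$ through it is $2\pi$.

On $\Omega'=\Omega\cap\{\nabla U\ne0\}$ put $n=\nabla U/|\nabla U|$ and
$U_{nn}=\langle(\nabla^2U)n,n\rangle$. Apply the divergence theorem in $\Omega$ to the
field $\frac12\log(|\nabla U|^2+\delta)\,\nabla U$ and let $\delta\downarrow0$. Monotone
and dominated convergence give
\begin{equation}\label{div}
-2\pi L+o(1)=2\pi\int\log|\nabla U|\,d\nu+\int_{\Omega'}U_{nn}\,dm_2.
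\end{equation}
We have $U_{nn}=\Delta U-\kappa|\nabla U|$, where $\kappa=\operatorname{div}n$ is the
curvature of the level curve.

By Sard's theorem almost every $u\in(u_0,L)$ is a regular value, and then $\{U=u\}$ is
a nonempty finite union of disjoint smooth Jordan curves. By the maximum principle
$U\le u$ inside each of them, so $n$ is its outer normal. The integral of $\kappa$ over
each curve is therefore $+2\pi$. The function $\kappa|\nabla U|$ is bounded on
$\Omega'$, and the coarea formula gives
$$
\int_{\Omega'}\kappa|\nabla U|\,dm_2=\int_{u_0}^L\int_{\{U=u\}}\kappa\,d\HH^1\,du
\ge2\pi(L-u_0).
$$
Since $\int_{\Omega'}\Delta U\,dm_2\le2\pi$, the last term of \eqref{div} is at most
$2\pi(1-L+u_0)$. Letting $L\to\infty$ we get $\int\log|\nabla U|\,d\nu\ge-1-u_0$.
\end{proof}

The second lemma replaces a complex measure by a positive one while keeping a
pointwise bound on the Cauchy integral.

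\begin{lemma}\label{positive}
Let $E$ be a compact set with connected complement, and let $w\ge0$ be a bounded
continuous function on $\C$ that is positive off $E$. Suppose that $\mu\in M$ satisfies
$$
\mu(E)\ne0,\qquad\mu|_{\C\setminus E}\ll m_2,\qquad|C^\mu|\le w\quad m_2\text{-a.e.}
$$
Then there is a compactly supported probability measure $\nu$ such that $\nu(E)>0$,
$C^\nu\in L^\infty(m_2)$, and $|C^\nu|\le w$ $m_2$-a.e.\ in a neighborhood of $E$.
\end{lemma}

\begin{proof}
Take an open disc $V\supset E$. Consider the functions $\phi=c+C^{\psi m_2}$, where
$c\in\R$ and $\psi\in C_0^\infty(V)$ is complex-valued. They are smooth, with
$\bar\partial\phi=-\pi\psi$ and $\phi(\infty)=c$. For a real $u\in C(\overline V)$ put
$$
q(u)=\inf\Big\{c+\int w|\psi|\,dm_2:\ \re\phi\ge u\text{ on }\overline V\Big\}.
$$
By the minimum principle outside $V$, every competitor satisfies $\re\phi\ge\min u$ on
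the whole sphere. So $\min u\le q(u)\le\max u$. The functional $q$ is monotone and
sublinear. Let $u_n=\max(0,1-n\dist(\cdot,E))$ and $\alpha=\lim q(u_n)\ge0$.

We claim that $\alpha>0$. If $\alpha=0$, then multiplying suitable competitors by $k$
we obtain functions $\phi_k=c_k+C^{\psi_km_2}$ with $c_k\ge0$ and
$$
\re\phi_k\ge0\text{ on }\C,\qquad\re\phi_k\ge k\text{ on }E,\qquad
c_k+\int w|\psi_k|\,dm_2\to0.
$$
Put $h_k=e^{-\phi_k}$. Then $|h_k|\le1$, $|\bar\partial h_k|\le\pi|\psi_k|$, and
$h_k\to0$ uniformly on $E$. By Liouville's theorem
$h_k=e^{-c_k}-\pi^{-1}C^{(\bar\partial h_k)m_2}$. Fubini's theorem gives
$$
\Big|\int h_k\,d\mu-e^{-c_k}\mu(\C)\Big|
=\frac1\pi\Big|\int C^\mu\,\bar\partial h_k\,dm_2\Big|\le\int w|\psi_k|\,dm_2,
$$
so $\int h_k\,d\mu\to\mu(\C)$.

Pass to a subsequence along which $h_k$ converges weak-$*$ in $L^\infty(m_2)$ to some
$H$. Since $w$ is continuous and positive off $E$, we have $\bar\partial h_k\to0$ in
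$L^1_{loc}(\C\setminus E)$, so $H$ is holomorphic in $\C\setminus E$. Outside
$\overline V$ the $h_k$ are holomorphic and bounded by $1$, and $h_k(\infty)\to1$. By the
maximum principle $H=1$ there, and by connectedness $H=1$ in $\C\setminus E$. Since
$\mu|_{\C\setminus E}\ll m_2$, it follows that $\int h_k\,d\mu\to\mu(\C\setminus E)$.
This contradicts $\mu(E)\ne0$ and proves the claim.

By the Hahn--Banach theorem, for each $n$ there is a linear functional that is
dominated by $q$ and equals $q(u_n)$ at $u_n$. As $q(u)\le\max u$, it is given by a
probability measure $\nu_n$ on $\overline V$. Let $\tau$ be a weak-$*$ limit point of
the $\nu_n$. For $n\ge k$ we have $\int u_k\,d\nu_n\ge q(u_n)\ge\alpha$, and hence
$\tau(E)\ge\alpha$. The measure $\tau$ is also dominated by $q$. Thus, for all
$\psi\in C^\infty_0(V)$,
$$
-\re\int\psi\,C^\tau dm_2=\int\re C^{\psi m_2}\,d\tau\le\int w|\psi|\,dm_2,
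$$
which means that $|C^\tau|\le w$ $m_2$-a.e.\ in $V$.

It remains to make the Cauchy integral bounded outside $V$. Take a small $\delta>0$ and
$\chi\in C_0^\infty(V)$ with $0\le\chi\le1$ and $\chi=1$ on the $2\delta$-neighborhood
of $E$. Let
$$
\nu=\chi\tau+\big((1-\chi)\tau\big)*\beta_{0,\delta}.
$$
Then $\nu(E)\ge\alpha$, and $C^\nu=C^\tau$ a.e.\ in the $\delta$-neighborhood of $E$.
The second summand has a bounded density with compact support, so its Cauchy integral
is bounded. So is that of the first, because
$|C^{\chi\tau}-\chi C^\tau|\le\|\nabla\chi\|_\infty$ a.e.
\end{proof}

At points of positive finite density we use the theorem of David and L\'eger \cite{Le}.

\begin{thmB}
Let $F\subset\C$ be a Borel set with $\HH^1(F)<\infty$. If $\HH^1|_F$ has finite Menger
curvature, then $\HH^1|_F$ is rectifiable.
\end{thmB}

\begin{proof}[Proof of Theorem \ref{rect}]
Let $Z=\{C^\mu=0\}$. On $Z$ we have $C^\mu_*<\infty$. By Corollary \ref{finite},
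$D^\mu_*<\infty$ $|\mu|$-a.e.\ on $Z$. Up to a null set, $Z$ is therefore the union of
the Borel sets
$$
Z_0=Z\cap\{\overline D{}^\mu=0\},\qquad
Z_n=Z\cap\{\overline D{}^\mu>1/n,\ C^\mu_*+D^\mu_*\le n\},\quad n\ge1.
$$

We start with a construction that serves in both cases. Every Borel set of positive
$|\mu|$-measure contains a compact set $E$ with connected complement and
$\mu(E)\ne0$. To find it, first pass to a subset of positive measure on which
$d\mu/d|\mu|$ lies in an arc of length $\pi/2$. Then remove a countable dense family of
horizontal lines and one of vertical lines, all $|\mu|$-null, and take a compact subset
of positive measure. The union of these lines is connected and dense in
$\C\setminus E$, so $\C\setminus E$ is connected.

Given such an $E$, let $\tilde\mu=\mu_\Phi$ with $\Phi=\frac14\dist(\cdot,E)$. This
measure agrees with $\mu$ on $E$ and is absolutely continuous with respect to $m_2$ off
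$E$. Put
$$
\omega(r)=\sup_{y\in E}\big(|C^\mu_r(y)|+P^\mu_r(y)\big).
$$
Suppose that $E\subset Z$. Using \eqref{smooth}, and \eqref{move} at a point of $E$
nearest to $x$, we get for $m_2$-a.e.\ $x$
\begin{equation}\label{omega}
C^{\tilde\mu}(x)=0\ \text{ if }x\in E,\qquad
|C^{\tilde\mu}(x)|\lesssim\omega(\dist(x,E))\ \text{ if }x\notin E.
\end{equation}

\smallskip
{\it The set $Z_0$ is null.} Suppose not. By Egorov's theorem we can choose
$E\subset Z_0$ as above so that $C^\mu_r\to0$ and $D^\mu_r\to0$ uniformly on $E$ as
$r\to0$. By \eqref{KP}, $\omega$ is bounded and $\omega(0+)=0$. By \eqref{omega},
$|C^{\tilde\mu}|\le w$ a.e.\ for a bounded continuous $w\ge0$ whose zero set is exactly
$E$. Let $\nu$ be the measure that Lemma \ref{positive} associates with $\tilde\mu$, and
let $\Lambda=\max(1,\|C^\nu\|_\infty)$.

Let $\nu_\delta$ be the convolution of $\nu$ with a smooth probability density supported
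in $B(0,\delta)$, and let $E_\delta$ be the closed $\delta$-neighborhood of $E$. For
small $\delta$ the measures $\nu_\delta$ are supported in a fixed disc $B(0,R)$, and
$$
|C^{\nu_\delta}|\le\Lambda\ \text{ on }\C,\qquad
|C^{\nu_\delta}|\le\max_{E_{2\delta}}w<1\ \text{ on }E_\delta,\qquad
\nu_\delta(E_\delta)\ge\nu(E)>0.
$$
Lemma \ref{entropy} gives
$$
-1-\log R\le\log\Lambda+\nu(E)\log\max_{E_{2\delta}}w.
$$
The right side tends to $-\infty$ as $\delta\to0$, a contradiction.

\smallskip
{\it The restriction of $\mu$ to $Z_n$, $n\ge1$, is rectifiable.} This case can also be
obtained from the $T(b)$ theorem of \cite{NTV3}; we deduce it from Lemma
\ref{positive}. By the standard density estimates \cite[Chapter 6]{Ma1},
$\HH^1(Z_n)<\infty$ and $|\mu|\ll\HH^1$ on $Z_n$. It suffices to show that the purely
unrectifiable part of $Z_n$ is $|\mu|$-null. If it is not, choose $E$ inside it. Now
$\omega\lesssim n$, so Lemma \ref{positive} applies to $\tilde\mu$ with a constant $w$.
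We get a positive $\nu$ with $\nu(E)>0$ and $C^\nu\in L^\infty(m_2)$. By Theorem A,
$\nu$ has linear growth and finite curvature. Hence $\nu|_E=f\,\HH^1|_E$ for some
$f\ge0$. For small $\delta>0$ the set $F=E\cap\{f>\delta\}$ has positive length, and
$\HH^1|_F\le\nu/\delta$ has finite curvature. By Theorem B this contradicts the pure
unrectifiability of $E$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
If $C^\mu=0$ $|\mu|$-a.e., then $\mu$ is rectifiable by Theorem \ref{rect}. A finite
rectifiable measure has a positive and finite linear density almost everywhere
\cite{Ma1}, so $|\mu|(\C\setminus R_\mu)=0$. Condition (a) now says that
$C^\mu_*\in L^1(|\mu|)$, and $\mu\equiv0$ by the theorem of \cite{MPV} quoted in the
introduction. Parts (b) and (c) were proved in Sections \ref{dens} and \ref{weak}.
\end{proof}

Rectifiability is deduced in \cite[Section 3]{MPV} from the equations $C^\mu=1$ and
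$C^\mu=z$, assumed to hold $|\mu|$-a.e., when $C^\mu_*$ is summable. That conclusion is
in fact local and needs no summability.

\begin{corollary}\label{hol}
Let $\mu\in M_c$ and let $f$ be holomorphic in an open set $\Omega$. Then the
restriction of $\mu$ to $\{z\in\Omega:\ C^\mu(z)=f(z)\}$ is rectifiable. In particular,
this set is $|\mu|$-null if $|\mu|$ vanishes on every rectifiable curve.
\end{corollary}

\begin{proof}
For a closed disc $B\subset\Omega$, apply Theorem \ref{rect} to
$\mu-(2\pi i)^{-1}f(\zeta)\,d\zeta|_{\partial B}$. In the interior of $B$ this measure
agrees with $\mu$, and its Cauchy integral is $C^\mu-f$. Countably many such interiors
cover $\Omega$.
\end{proof}

\noindent{\bf Remarks.}

1) The fact that $Z_0$ is null contains Wolff's theorem \cite{W} that planar harmonic
measure is carried by a set of $\sigma$-finite length. Let $\mu$ be harmonic measure at
infinity for a compact set of positive capacity, and let $G\ge0$ be Green's function,
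extended subharmonically to $\C$. Then $G=0$ $\mu$-a.e. If $G(z)=0$ and
$\overline D{}^\mu(z)=0$, Jensen's formula shows that the mean of $G$ over
$\partial B(z,r)$ is $o(r)$. So the mean of $\nabla G$ over $B(z,r)$ tends to zero, which
gives $C^\mu(z)=0$. Hence $\overline D{}^\mu>0$ $\mu$-a.e.

2) Part (b) of Theorem \ref{main} extends to complex measures $\mu=b|\mu|$ with $b$
Lipschitz. In that case $C^{|\mu|}_*\le C^\mu_*+\operatorname{Lip}(b)\|\mu\|$
$|\mu|$-a.e., so Theorem \ref{growth} for $|\mu|$ yields condition (c). It also extends,
directly by (c), to complex measures of linear growth. We do not know whether
$|\mu|\{C^\mu_*>t\}=o(1/t)$ suffices for every $\mu\in M_c$.

\begin{thebibliography}{99}

\bibitem{APR} L. Ambrosio, A. C. Ponce, R. Rodiac, Critical weak-$L^p$
differentiability of singular integrals, arXiv:1810.03924.

\bibitem{Ca} L. Carleson, On the support of harmonic measure for sets of Cantor type,
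Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 113--123.

\bibitem{Fo} F. Forelli, Analytic measures, Pacific J. Math. 13 (1963), 571--578.

\bibitem{Ga} T. W. Gamelin, Uniform Algebras, Prentice-Hall, 1969.

\bibitem{JN} B. Jaye, F. Nazarov, Reflectionless measures for Calder\'on--Zygmund
operators I, arXiv:1409.8556.

\bibitem{JP} P. W. Jones, A. G. Poltoratski, Asymptotic growth of Cauchy transforms,
Ann. Acad. Sci. Fenn. Math. 29 (2004), 99--120.

\bibitem{JW} P. W. Jones, T. H. Wolff, Hausdorff dimension of harmonic measures in the
plane, Acta Math. 161 (1988), 131--144.

\bibitem{Le} J. C. L\'eger, Menger curvature and rectifiability, Ann. of Math. 149
(1999), 831--869.

\bibitem{Ma1} P. Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge
University Press, 1995.

\bibitem{Ma2} P. Mattila, Cauchy singular integrals and rectifiability of measures in
the plane, Adv. Math. 115 (1995), 1--34.

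\bibitem{Me} M. S. Melnikov, Analytic capacity: a discrete approach and the curvature
of measure, Sb. Math. 186 (1995), 827--846.

\bibitem{MPV} M. Melnikov, A. Poltoratski, A. Volberg, Uniqueness theorems for Cauchy
integrals, Publ. Mat. 52 (2008), 289--314; arXiv:0704.0621.

\bibitem{NTV1} F. Nazarov, S. Treil, A. Volberg, Cauchy integral and
Calder\'on--Zygmund operators on nonhomogeneous spaces, Internat. Math. Res. Notices
1997, no. 15, 703--726.

\bibitem{NTV2} F. Nazarov, S. Treil, A. Volberg, Weak type estimates and Cotlar
inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces, Internat.
Math. Res. Notices 1998, no. 9, 463--487.

\bibitem{NTV3} F. Nazarov, S. Treil, A. Volberg, The $Tb$-theorem on non-homogeneous
spaces that proves a conjecture of Vitushkin, arXiv:1401.2479.

\bibitem{T1} X. Tolsa, $L^2$-boundedness of the Cauchy integral operator for continuous
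measures, Duke Math. J. 98 (1999), 269--304.

\bibitem{T2} X. Tolsa, Growth estimates for Cauchy integrals of measures and
rectifiability, Geom. Funct. Anal. 17 (2007), 605--643.

\bibitem{T3} X. Tolsa, Analytic Capacity, the Cauchy Transform, and Non-homogeneous
Calder\'on--Zygmund Theory, Progress in Mathematics 307, Birkh\"auser, 2014.

\bibitem{TV} X. Tolsa, J. Verdera, May the Cauchy transform of a non-trivial finite
measure vanish on the support of the measure?, Ann. Acad. Sci. Fenn. Math. 31 (2006),
479--494.

\bibitem{W} T. H. Wolff, Plane harmonic measures live on sets of $\sigma$-finite
length, Ark. Mat. 31 (1993), 137--172.

\end{thebibliography}
\end{document}
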